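\documentclass[a4paper]{amsbook}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{chapter}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{fact}[thm]{Facts}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\F}{\mathbf F}
\newcommand{\T}{\mathbf T}\newcommand{\Witt}{\mathbb W}\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ev}{ev}

\begin{document}
\title{Maximal tori in $\lambda$-rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
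\begin{abstract}
We show that every Noetherian $p$-adic $\lambda$-domain with a Chern
character has a maximal torus and a Weyl group. This gives a purely
algebraic characterization of the $K$-theory rings of connected
$p$-compact groups. As an application we solve the $K$-theory form of
Steenrod's realization problem: every $\lambda$-ring structure on
$\Z[[x_1,\dots,x_n]]$ whose $\gamma$-filtration defines the usual topology
comes from a finite loop space.
\end{abstract}
\maketitle
\tableofcontents

\chapter{Introduction}

A connected $p$-compact group $X$ has a maximal torus $T$ and a Weyl group
$W$ \cite{DW}, and it is determined by the resulting root datum. This was
proved for odd primes in \cite{AGMV}, and for $p=2$ by M{\o}ller \cite{M}
and Andersen and Grodal \cite{AG}. The torus, on which everything else
rests, is extracted from the space $BX$ by homotopy fixed point methods.
An older programme, going back to Steenrod, asks how much of Lie theory is
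already forced by the operations on a cohomology ring. Adams and Wilkerson
\cite{AW} found a mod $p$ torus and a Weyl group in suitable integral
domains over the Steenrod algebra, and the realizable polynomial
cohomology rings are now known \cite{AGs}.

Ordinary cohomology has two drawbacks here. The ring $H^*(BX;\F_p)$ need
not be a domain when $X$ has torsion, and many polynomial algebras over
the Steenrod algebra belong to no space. $K$-theory does not have the
first drawback. Let $L$ be the character lattice of $T$, and write
$$\Z_p[[L]]=K^0(BT;\Z_p)=\Z_p[[q_1-1,\dots,q_n-1]],\qquad \psi^kq_i=q_i^k .$$
Jeanneret and Osse \cite{JO} proved that $K^0(BX;\Z_p)=\Z_p[[L]]^W$ for
every connected $X$. We shall prove the converse, so that $K$-theory does
not have the second drawback either.

\begin{defn}\label{defn:lambda}
A \emph{$p$-adic $\lambda$-domain} is a complete Noetherian local domain
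$R\supset\Z_p$ with an augmentation $R\to\Z_p$, with kernel $I$, and with
augmented ring endomorphisms $\psi^k$, $k\ge1$, such that
\begin{enumerate}
\item $\psi^k\psi^l=\psi^{kl}$, $\psi^p(x)\equiv x^p\bmod p$, and $\psi^k$ is
bijective when $p\nmid k$;
\item the completion of $R[1/p]$ at $I$ is the completion of a finitely
generated graded algebra $P(R)=\bigoplus_{d\ge0}P_d$, where $P_0=\Q_p$ and
$\psi^k=k^d$ on $P_d$.
\end{enumerate}
\end{defn}

The second axiom says that $R$ has a Chern character. We can now state the
main result.

\begin{thm}\label{thm:main}
Let $R$ be a $p$-adic $\lambda$-domain, where $p$ is any prime.
\begin{enumerate}
\item The normalization of $R$ is isomorphic, with its Adams operations, to
$\Z_p[[L]]^W$ for a $\Z_p$-lattice $L$ and a finite group $W\subset\GL(L)$.
The pair $(W,L)$ is unique up to isomorphism.
\item $R\cong K^0(BX;\Z_p)$ for some connected $p$-compact group $X$ if and
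only if $R$ is normal and $P(R)$ is a polynomial algebra. In particular this
holds when $R$ is a power series ring. For odd $p$, $X$ is unique.
\end{enumerate}
\end{thm}

Thus, at odd primes, connected $p$-compact groups correspond bijectively
to a class of rings whose definition mentions neither spaces nor
reflections. There is also an integral version.

\begin{thm}\label{thm:integral}
Let $R=\Z[[x_1,\dots,x_n]]$ carry a $\lambda$-ring structure, augmented by the
constant term, whose $\gamma$-filtration defines the $(x_1,\dots,x_n)$-adic
topology. Then there is a simply connected space $B$ such that $\Omega B$ is
homotopy equivalent to a finite complex and $K^0(B)\cong R$ as
$\lambda$-rings.
\end{thm}

\begin{cor}\label{cor:spaces}
Let $Y$ be a connected CW complex of finite type. Suppose that
$K^0(Y;\Z_p)$ is a normal Noetherian domain and that its skeleton filtration
defines the $I$-adic topology. Then
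$$K^0(Y;\Z_p)\cong K^0(BT;\Z_p)^W,\qquad
H^{\mathrm{even}}(Y;\Q_p)\cong H^*(BT;\Q_p)^W$$
for a torus $T$ of some rank $n$ and a finite group $W\subset\GL_n(\Z_p)$. If
$K^0(Y;\Z_p)$ is a power series ring, then $W$ is a reflection group.
\end{cor}

No assumption is made here on $\Omega Y$ or on the torsion in $H^*(Y;\Z)$.

These results follow from a theorem about the single operation
$\ph=\psi^p$. A lift $\ph$ of Frobenius has a distinguished fixed point $o$ in
characteristic zero. We call $\ph$ \emph{postcritically finite} if each divisor
of $\Spec R[1/p]$ along which it ramifies has a finite forward orbit. (See
Chapter~\ref{cha:frob} for the precise definitions.)

\begin{thm}\label{thm:dyn}
Let $(R,\ph)$ be a normal Frobenius domain with algebraically closed residue
field $k$, and let $O$ be the ring of Witt vectors of $k$. The following are
equivalent.
\begin{enumerate}
\item $\ph$ is \'etale at $o$ and postcritically finite.
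\item $(R,\ph)\cong O[[L]]^W$ for a $\Z_p$-lattice $L$ and a finite group
$W\subset\GL(L)$, where $\ph$ is the Frobenius on $O$ and $\ph(q_i)=q_i^p$.
\end{enumerate}
The pair $(W,L)$ is then unique up to isomorphism.
\end{thm}

The proof of Theorem~\ref{thm:dyn} has three steps and no case-by-case
checking. First we show that $R/p$ is normal (\ref{prop:normal}). Next, a
count of intersection numbers shows that the iterated preimages of a fixed
divisor form a single chain (\ref{prop:chain}). It follows that $\ph$ is a
covering map of an orbifold, and that this orbifold is a finite quotient of
a smooth germ at $o$ (\ref{prop:local}). Finally, the invariants of this
finite group extend to $\ph$-invariant symmetric differentials on $R$
(\ref{prop:inv}), and from these we recover the Weyl group and the
characters of the torus. The theorems stated above are proved in
Chapter~\ref{cha:proofs}. The classification of $p$-compact groups is used
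only to pass from $(W,L)$ to $X$. We make no claim about the homotopy type of
the space $Y$ in \ref{cor:spaces}.

Related work on $\lambda$-rings is due to Wilkerson \cite{Wi}, to Osse
\cite{Os}, who characterized representation rings starting from elements
of finite $\lambda$-dimension, to Clauwens \cite{Cl}, who classified the
$\lambda$-structures on $\Z[x]$, and to Yau \cite{Ya}, who studied the moduli
of $\lambda$-structures on power series rings. Our rings are not assumed to
have any nonconstant element of finite $\lambda$-dimension, so there is no
splitting principle to start from. In one variable, \ref{thm:dyn} overlaps
with the known cases of Lubin's conjecture on commuting power series
\cite{Lu,Be,Sp}. The use of orbifolds is borrowed from complex dynamics
\cite{DH,DS}. The lattice of Frobenius-fixed differentials is a familiar tool
\cite{Mo,AWZ}. Lemma~\ref{lemma:height} is modelled on Fontaine's modules of
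finite height \cite{Fo}, and Lemma~\ref{lemma:log} is a form of Dwork's lemma.

\chapter{Frobenius domains}\label{cha:frob}

We set up the notation and determine the special fibre of a normal domain
with a Frobenius lift. Standard facts are listed in Chapter~\ref{cha:misc}.

\begin{defn}
A \emph{Frobenius domain} is a complete Noetherian local domain $(R,\fm,k)$ of
characteristic $0$, with $\operatorname{char}k=p$ and $[k:k^p]<\infty$, together
with a ring endomorphism $\ph$ such that $\ph(x)\equiv x^p\bmod p$.
\end{defn}

We write $\ph(x)=x^p+p\delta(x)$. The map $\ph$ is finite because it is finite
modulo $p$, and it is then injective for dimension reasons. Let $f=\Spec\ph$,
so that $f(\fa)=\ph^{-1}(\fa)$. This map is surjective, and
$f^{-1}(\fq)=\{\fq\}$ for every prime $\fq$ containing $p$. The other primes are
called \emph{horizontal}. By a \emph{divisor} we mean a horizontal prime of
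height one. We say that $\fa$ \emph{passes through} $\fq$ if $\fa\subset\fq$.

\section{Periodic primes}

For a prime $\fq\ni p$ there is a canonical equivariant map from $R_\fq$ to the
Witt vectors of the perfect closure of $k(\fq)$ (\ref{fact:delta}). Let $v_\fq$
be its composite with the $p$-adic valuation, and let $I_\fq\subset R$ be its
kernel. Then $I_\fq$ is a horizontal prime fixed by $f$, and
\begin{equation}\label{eq:v}
v_\fq(x)\in\{0,1,2,\dots,\infty\},\qquad v_\fq(\ph x)=v_\fq(x),\qquad
v_\fq(x)>0\iff x\in\fq R_\fq .
\end{equation}
We write $I=I_\fm$, and $o$ for the corresponding point of $\Spec R[1/p]$.

\begin{lemma}\label{lemma:periodic}
\begin{enumerate}
\item A periodic horizontal prime $\fa\subset\fq$ is contained in $I_\fq$. In
particular, all periodic horizontal primes pass through $o$.
\item If $\Lambda$ is a finite set of horizontal primes with
$f^{-1}\Lambda\subset\Lambda$, then $f$ permutes $\Lambda$, and its members pass
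through $o$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that $v_\fq(x)=a<N<\infty$. We claim that
$\ph^j(x)\in p^aR_\fq^\times+\fq^NR_\fq$ for all large $j$. This is clear for
$a=0$. If $a>0$, write $\ph^i(x)=x^{p^i}+py$ with $p^i\ge N$. Then
$x^{p^i}\in\fq^NR_\fq$ and $v_\fq(y)=a-1$, so the claim follows by induction. If
such an $x$ were in $\fa$, we would get
$p^a\in\bigcap_N(\fa+\fq^N)R_\fq=\fa R_\fq$, which is false.

(2) Every member of $\Lambda$ has a preimage, so $f^{-1}\Lambda=\Lambda$ and $f$ is
bijective on $\Lambda$. Now use (1).
\end{proof}

\section{Normalization}

\begin{lemma}\label{lemma:height}
Let $R$ be a normal domain that is a finite extension of a Frobenius domain
$R_0$, and suppose that $\ph$ extends to $R$. Let $\fp$ be a prime of $R$ such that
$\fp R_\fp=pR_\fp$ and $\ph(x)\equiv x^p\bmod\fp$ for all $x\in R$. Then
$\fp=pR$. In particular, $R$ is a Frobenius domain.
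\end{lemma}
\begin{proof}
The completion $\cO$ of $R_\fp$ has a Frobenius lift, and hence an equivariant
map $w\colon\cO\to\Witt(k(\fp))$ to the Witt vectors. Let $N$ be the
normalization of $R/\fp$, and put $A=w^{-1}(\Witt(N))$. Then $R_0\subset A$.

We show that $R\subset A$. Fix $i$. Since $R$ is a finite $R_0$-module, there is
a nonzero $h\in N$ such that, for every $x\in R$, the Witt vector $[h]w(x)$ has
its coordinates of index $\le i$ in $N$. Write $w(x)=(x_0,x_1,\dots)$ and apply
this to $\ph^j(x)$. We find that $h^{p^i}x_i^{p^j}\in N$ for all $j$. As $N$ is
normal and Noetherian, $x_i\in N$.

Since $w(px)=(0,x_0^p,x_1^p,\dots)$ and $N$ is normal, $A\cap p\cO=pA$. Thus
$A/pA$ embeds in $N$, which is a finite $R$-module. As $A$ is $p$-adically
separated, $A$ is finite over $R$. Moreover $(A/pA)_\fp=k(\fp)$, so
$A_\fp=R_\fp$ by Nakayama's lemma. The normality of $R$ gives $A=R$, and
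therefore $\fp=R\cap p\cO=pR$.
\end{proof}

\begin{prop}\label{prop:normalization}
The normalization $R^\nu$ of a Frobenius domain $R$ is a Frobenius domain, and
$pR^\nu$ is a prime ideal.
\end{prop}
\begin{proof}
Let $S$ be the localization of $R$ at a minimal prime over $p$, and let
$S_\infty$ be the colimit of $S$ along $\ph$. The ring $S_\infty/p$ is the
perfection of an Artin local ring, hence a field. So $S_\infty$ is a local domain
with maximal ideal $(p)$.

Only finitely many valuations $v$ of $\Frac S$ with $v(p)=1$ dominate $S$, and
this set is stable under $v\mapsto v\circ\ph$. If a nonzero $x\in S$ lies in
$p^mS_\infty$, then $\ph^j(x)\in p^mS$ for some $j$, so $m\le\max_vv(x)$. Hence
$S_\infty$ is a discrete valuation ring. It contains $R^\nu$, and
\ref{lemma:height} applies to $\fp=R^\nu\cap pS_\infty$.
\end{proof}

\section{Differentials and the special fibre}

From now until the end of Chapter~\ref{cha:torus}, $R$ is a normal Frobenius
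domain of dimension $n+1$ and $k$ is algebraically closed. Let
$O=\Witt(k)\subset R$, with Frobenius $\sigma=\ph|O$, and put $K=O[1/p]$ and
$F=\Frac R$. Then $R=O\oplus I$, $\delta(I)\subset I$, and
\begin{equation}\label{eq:contract}
\ph(I)\subset pI+I^p\subset\fm I .
\end{equation}
Let $\Omega$ be the module of continuous differentials of $R$ over $O$
(\ref{fact:diff}). We use the semilinear operator $\ph_1=p^{-1}\ph^*$ on
$\Omega_F=\Omega\otimes_RF$.

\begin{lemma}\label{lemma:unit}
The localization $\Omega_{(p)}$ is free of rank $n$, and $\ph_1$ takes a basis of
it to a basis.
\end{lemma}
\begin{proof}
Let $x_1,\dots,x_n$ lift a $p$-basis of $\Frac(R/p)$. The $dx_i$ generate
$\Omega_{(p)}$, which has rank $n$, so they form a basis. We have
$\ph_1(dx_i)=x_i^{p-1}dx_i+d\delta(x_i)$. Modulo $p$, the exterior product of
these forms differs by an exact form from
$(x_1\cdots x_n)^{p-1}dx_1\wedge\dots\wedge dx_n$. The latter is not exact, so the
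product is nonzero modulo $p$.
\end{proof}

\begin{prop}\label{prop:normal}
The ring $R/p$ is normal. If $\fq\ni p$ has height two, then $R_\fq$ is regular
and $\Omega_\fq$ is free.
\end{prop}
\begin{proof}
The extension of discrete valuation rings $\ph(R_{(p)})\subset R_{(p)}$ has degree
$p^n$. Its module of relative differentials is $\Omega_{(p)}/p$
(\ref{lemma:unit}), so its different is $(p^n)$. Since $R$ is normal,
$\theta=p^{-n}\ph^{-1}\circ\operatorname{Tr}_{F/\ph F}$ therefore maps $R$ to $R$.
It satisfies $\theta\ph=1$. Consequently, if $x\in\Frac(R/p)$ and $x^p\in R/p$,
then $x=\theta(x^p)\in R/p$.

For any prime $\fq\ni p$, the completed strict henselization of $R_\fq$ is a
normal Frobenius domain (\ref{fact:delta}, \ref{fact:comm}). Its reduction
modulo $p$ is a domain by \ref{prop:normalization}. So $R/p$ is geometrically
unibranch, and every element of its normalization has a $p^j$th power in $R/p$
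for some $j$. By the first paragraph, $R/p$ is normal. The last assertion
follows because $R_\fq/p$ is a discrete valuation ring.
\end{proof}

For a divisor $D$, let $e(D)$ be the ramification index of
$\ph\colon R_{f(D)}\to R_D$. The determinant of $\ph^*$ on $\Omega$ vanishes to
order $e(D)-1$ along $D$ (\ref{fact:diff}). We call $D$ \emph{critical} if
$e(D)>1$. There are finitely many critical divisors, and $\ph$ is
postcritically finite if each of them has a finite orbit under $f$.

\chapter{The ramification of a Frobenius lift}\label{cha:ram}

In this chapter and the next we assume that $\ph$ is \'etale at $o$ and
postcritically finite, and that $n\ge1$.

\section{The preimages of a periodic divisor}

Let $Z$ be a periodic divisor and $\fq$ a minimal prime over $Z+pR$. Then $\fq$
has height two, so $Z=I_\fq$ by \ref{lemma:periodic}. Thus $Z$ is fixed, and it
is the only periodic divisor through $\fq$. Also $e(Z)=1$, because $Z$ passes
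through $o$.

Put $v=v_\fq$. The ring $R_\fq$ is factorial (\ref{prop:normal}). Let $z$
generate $ZR_\fq$, and write $\ph(z)=zg$. Then $g\notin ZR_\fq$ and
$g\equiv z^{p-1}\bmod p$, so $0<v(g)<\infty$. By \ref{lemma:unit}, the
determinant of $\ph^*$ in a basis of $\Omega_\fq$ has the form $p^nJ$, where
$J\in R_\fq$ is not divisible by $p$.

\begin{lemma}\label{lemma:jac}
$v(J)=v(g)-1$.
\end{lemma}
\begin{proof}
Modulo $Z$ we have $\ph^*dz=g\,dz$. Hence $p^nJ=gJ_Z$ in $\Frac(R/Z)$, where
$\ph^*\eta=J_Z\eta$ for a nonzero $(n-1)$-form $\eta$ on $R/Z$. Replacing $\eta$
by $h\eta$ multiplies $J_Z$ by $\ph(h)/h$, and this does not change $v(J_Z)$.
Now $R/Z$ is a Frobenius domain of dimension $n$, and $v$ is centred on its
height one prime $\fq/Z$. By \ref{prop:normalization}, $v$ is the $p$-adic
valuation of the normalization of $R/Z$. So $v(J_Z)=n-1$ by \ref{lemma:unit}.
\end{proof}

\begin{prop}\label{prop:chain}
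For each $i\ge0$ there is exactly one divisor $Z_i$ whose orbit reaches $Z$ for
the first time after $i$ steps.
\end{prop}
\begin{proof}
For $i\ge1$ let $\Lambda_i$ be the finite set of such divisors. Each of them
passes through $\fq$, by going-up and because $f^{-1}(\fq)=\{\fq\}$. Conversely,
the orbit of a critical divisor through $\fq$ consists of divisors through $\fq$
and is finite. It therefore reaches $Z$.

For $D\in\Lambda_i$, let $a(D)$ be the value of $v$ on a generator of $DR_\fq$.
This is a positive integer by \eqref{eq:v}. Put
$$A_i=\sum_{D\in\Lambda_i}a(D),\qquad C_i=\sum_{D\in\Lambda_i}(e(D)-1)a(D).$$
Factor $g$, and the images under $\ph$ of the generators just chosen, into primes
of $R_\fq$. None of them is divisible by $p$. Since $v\circ\ph=v$, we get
$$v(g)=A_1+C_1,\qquad A_i=A_{i+1}+C_{i+1}.$$
Factoring $J$ gives $\sum_iC_i=v(J)$. By \ref{lemma:jac}, $A_i=1$ for all large
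$i$, so $\Lambda_i$ has exactly one member for these $i$. Since $f$ maps
$\Lambda_{i+1}$ onto $\Lambda_i$, the same is true for every $i$.
\end{proof}

\begin{cor}\label{cor:nu}
There is a function $\nu$ from divisors to positive integers, equal to $1$ with
finitely many exceptions, such that $\nu(f(D))=e(D)\nu(D)$ for every divisor $D$.
\end{cor}
\begin{proof}
Each critical divisor lies in one of the disjoint chains of \ref{prop:chain}. Put
$\nu(Z_i)=\prod_{j>i}e(Z_j)$ on each chain, and $\nu=1$ elsewhere.
\end{proof}

\begin{exmp}
For $\mathrm{SU}(2)$ at $p=2$ we have $R=O[[x]]$, $x=q+q^{-1}-2$ and
$\ph(x)=x^2+4x$. The chain of the fixed point begins with $0,-4,-2$, and only
$-2$ is critical. Thus $\nu(0)=\nu(-4)=2$. These are the two points of $T/W$ with
nontrivial isotropy.
\end{exmp}

\section{The structure of $R$ at the fixed point}

\begin{lemma}\label{lemma:dense}
The set $\bigcup_jf^{-j}(o)$ is dense in $\Spec R[1/p]$.
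\end{lemma}
\begin{proof}
The map $f$ is open because $R$ is normal, so the closure $Y$ of this set
satisfies $f^{-1}Y=Y$. Apply \ref{lemma:periodic}.(2) to the generic points of the
components of $Y$ of maximal dimension. If $\fa$ is one of them, then for some $m$
we have $f^{-m}(\fa)=\{\fa\}$, and $f^m$ is \'etale at $\fa$. So the degree $\rho$
of $\ph^m$ on $R/\fa$ equals its degree $p^{mn}$ on $R$.

Let $\dim R/\fa=n'+1$, and localize $R/\fa$ at a minimal prime $\fp$ over $p$. Let
$l$ be the length of the resulting ring modulo $p$. Its length as a module over
itself through $\ph^m$ is both $\rho l$ and $[k(\fp):k(\fp)^{p^m}]l=p^{mn'}l$.
Hence $n'=n$ and $\fa=0$.
\end{proof}

Let $H$ be the strict henselization of $R_I$. It is a normal domain with residue
field $\overline K$. We define $\nu$ on its height one primes by restriction to $R$.
Since $\ph$ is \'etale at $o$, it extends to an automorphism of $H$. This
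automorphism preserves $\nu$ (\ref{cor:nu}) and acts on $\overline K$ by an isometry.

\begin{prop}\label{prop:local}
There is a regular local ring $B$, finite over $H$, with the following properties.
\begin{enumerate}
\item The ramification index at each height one prime of $B$ is the value of $\nu$
on the prime below it.
\item $H=B^G$ for a finite group $G$ of automorphisms of $B$.
\item $\ph$ extends to an automorphism of $B$ normalizing $G$.
\end{enumerate}
\end{prop}
\begin{proof}
By \ref{lemma:dense}, there is a point $y\in f^{-j}(o)$ at which $R$ is regular and
through which no divisor with $\nu>1$ passes. Let $B$ be the strict henselization at
$y$, made into a finite $H$-algebra by $\ph^j$. Then (1) follows from \ref{cor:nu}.

Let $B'$ be any normal domain that is finite over $H$ and satisfies (1). By
Abhyankar's lemma, the normalization of any compositum of $B$ and $B'$ is unramified
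over $B$ in codimension one. By purity it is \'etale over $B$, and hence equal to
$B$. Taking for $B'$ the conjugates of $B$ over $H$ proves (2). Taking the image of
$B$ under an extension of $\ph$ to the algebraic closure of $\Frac H$ proves (3).
\end{proof}

\chapter{The maximal torus}\label{cha:torus}

We now pass from the local group $G$ to a Weyl group and a torus for $R$ itself.

\section{Invariant differentials}

Let $V$ be the cotangent space of $B$. It has dimension $n$ over $\overline K$, and
$G$ acts faithfully on it. It is the fibre of the free $B$-module $\Omega_B$ spanned
by $dB$ in $\Omega_F\otimes_F\Frac B$. The operator $\ph_1$ induces a semilinear
bijection $\Phi$ of $V$ that normalizes $G$.

Let $\T$ be one of the functors $\Sym^d$, $d\ge0$, or $(\Lambda^n)^{\otimes m}$,
$m\in\Z$. Define $M(\T)$ to be the set of $s\in\T(\Omega_F)$ such that
\begin{itemize}
\item $s\in\T(\Omega_{(p)})$, and
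\item for every divisor $D$, $s\in\T(\Omega_C)$, where $C$ is a discrete valuation
ring of ramification index $\nu(D)$ over $R_D$ in a finite extension of $F$, and
$\Omega_C$ is the $C$-span of $dC$.
\end{itemize}
The choice of $C$ is immaterial, as any two choices have a common unramified
extension. At all but finitely many $D$ the condition reads $s\in\T(\Omega_D)$. So
$M(\T)$ is a finitely generated reflexive $R$-module.

The module $M(\T)$ is stable under $\T(\ph_1)$. At $p$ this follows from
\ref{lemma:unit}. At $D$ it holds because $C$, viewed through $\ph$, has
ramification index $\nu(f(D))$ over $R_{f(D)}$.

By \ref{prop:local}.(1), the reflexive $H$-modules $M(\T)\otimes_RH$ and
$\T(\Omega_B)^G$ agree in codimension one, so they are equal. Passing to the fibre
gives an $O$-linear map
\begin{equation}\label{eq:ev}
\ev\colon M(\T)/IM(\T)\longrightarrow\T(V)^G .
\end{equation}
It intertwines $\T(\ph_1)$ and $\T(\Phi)$, and its image spans the target over
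$\overline K$.

\begin{lemma}\label{lemma:bounded}
The matrices of the operators $\Phi^j$, $j\in\Z$, in a basis of $V$ have bounded
entries.
\end{lemma}
\begin{proof}
The image of \eqref{eq:ev} is a finitely generated $O$-module stable under
$\T(\Phi)$. So all forward orbits in $\T(V)^G$ are bounded. For $u\in V$ and $j\ge0$,
the vector $\Phi^ju$ is a root of the monic polynomial obtained by applying $\Phi^j$
to the coefficients of $\prod_{g\in G}(X-gu)$. These coefficients lie in $\Sym(V)^G$,
so they stay bounded. As the Gauss norm on $\Sym(V)$ is multiplicative, the vectors
$\Phi^ju$ are bounded. The functor $\T=(\Lambda^n)^{\otimes-|G|}$ shows that the
inverses of the determinants of the $\Phi^j$, $j\ge0$, are bounded as well. Cramer's
rule now deals with $j<0$.
\end{proof}

\begin{prop}\label{prop:inv}
There are homogeneous elements $s_1,\dots,s_r$ of positive degree in
$\Sym(\Omega_F)\cap\Sym(\Omega_B)$ that are fixed by $\Sym(\ph_1)$ and have no
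nontrivial common zero, either on $V^*$ or over an extension field of $F$.
\end{prop}
\begin{proof}
Let $M=M(\Sym^d)$. The module $M/IM$ is the sum of a part generated by fixed
elements and a part on which $\ph_1$ is topologically nilpotent (\ref{fact:semi}).
The map $\ev$ kills the second part, by \ref{lemma:bounded}. If $x\in M$ is fixed
modulo $IM$, its iterates converge, by \eqref{eq:contract}, to a fixed element
congruent to $x$. So the values of the fixed elements of $M$ span $\Sym^d(V)^G$.

The invariants of positive degree of a finite group have no nontrivial common zero.
We can therefore choose fixed elements $s_i$ with this property on $V^*$. They define
a closed subscheme of projective space over the local ring $B$ whose closed fibre is
empty. Hence this subscheme is empty.
\end{proof}

\section{The Weyl group}

Let $\cO$ be the completed strict henselization of $R_{(p)}$, and let $L$ be the
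group of fixed points of $\ph_1$ on $\Omega\otimes_R\cO$. By \ref{lemma:unit} and
\ref{fact:semi}, $L$ is a $\Z_p$-lattice of rank $n$, and
$\Omega\otimes_R\cO=L\otimes_{\Z_p}\cO$. Let $F'\subset\cO[1/p]$ be the field
generated over $F$ by the coordinates of the elements of $L$ in a basis of
$\Omega_F$. Let $R'$ be the integral closure of $R$ in $F'$.

\begin{prop}\label{prop:W}
\begin{enumerate}
\item $R'$ is a normal Frobenius domain, and $R=(R')^W$ for a finite group $W$ that
commutes with $\ph$ and acts faithfully on $L$.
\item Let $\omega_1,\dots,\omega_n$ be a basis of $L$. The completion of $R'[1/p]$ at
its fixed point $o'$ is $K[[t_1,\dots,t_n]]$, where $dt_i=\omega_i$ and
$\ph(t_i)=pt_i$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The $s_i$ of \ref{prop:inv} are fixed, so they lie in $\Sym(L[1/p])$. As they
have no nontrivial common zero, every $\omega\in L$ is integral over
$\Q_p[s_1,\dots,s_r]$. Evaluating an integral equation on the vectors of a dual basis
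shows that the coordinates of $\omega$ are algebraic over $F$. So $F'/F$ is finite.
The equations $\ph_1\omega=\omega$ show that $\ph(F')\subset F'$. By
\ref{lemma:height}, applied to $\fp=R'\cap p\cO$, the ring $R'$ is a Frobenius domain
and $pR'$ is prime.

Let $E$ be the $p$-adic completion of $F$. Since there is only one prime above $p$,
we have $[F':F]=[F'E:E]$. The Galois group of the maximal unramified extension of $E$
commutes with $\ph$, so it preserves $L$ and $F'$. It follows that $F'/F$ is Galois,
with the same group $W$ as $F'E/E$. This group acts faithfully on $L$ by the
definition of $F'$.

(2) Let $B'$ be the integral closure of $B$ in a compositum of $\Frac B$ and $F'$. It
is local with residue field $\overline K$. The integral equations used above show that
$L\subset\Omega_B\otimes_BB'$, so there is a reduction map $L\to V$. Its image spans
$V$, since the $s_i\in\Sym(L[1/p])$ have no nontrivial common zero on $V^*$. Thus the
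$\omega_i$ reduce to a basis of $V$. The Galois group of $B'$ over $B$ preserves $L$ and
acts trivially on $V$, so it acts trivially on $L$. Hence $B'=B$, and the $\omega_i$
form a basis of $\Omega_B$.

The group $W$ fixes $o'$, which is therefore the only point above $o$. The strict
henselization of $R'$ at $o'$ lies between $H$ and $B$. The corresponding subgroup of
$G$ fixes $L$, hence $V$, and is trivial. So $R'$ is regular at $o'$, and the
$\omega_i$ are a basis of the differentials there.

For $\omega\in L$ we have $\ph^*d\omega=p\,d\omega$. But $\ph^*$ is divisible by $p^2$ on
$\Lambda^2\Omega\otimes\cO$, so $d\omega=0$. Let $t_i$ be the formal primitive of
$\omega_i$ that vanishes at $o'$. The $t_i$ are coordinates, and $\ph(t_i)=pt_i$
because $\ph^*\omega_i=p\omega_i$.
\end{proof}

\section{The characters of the torus}

We identify $L$ with $\sum_i\Z_pt_i$ and view $R'$ as a subring of
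$K[[t_1,\dots,t_n]]$. The inclusion is continuous for the topology of coefficientwise
$p$-adic convergence. In this section $I$ denotes the ideal of $o'$ in $R'$.

\begin{lemma}\label{lemma:log}
The homomorphism $\mathcal L(u)=p^{-1}\log(\ph(u)/u^p)$ maps $1+I^2$ bijectively onto
$I^2$.
\end{lemma}
\begin{proof}
Let $m\ge2$. The formulas of \ref{fact:delta} show that $\delta$ preserves $I^m$ and
induces a semilinear endomorphism of $I^m/I^{m+1}$. For $a\in I$ and $b\in I^{m-1}$ we
have $\delta(ab)\equiv p\delta(a)\delta(b)\bmod I^{m+1}$. So this endomorphism vanishes
modulo $p$, and $\delta-1$ is bijective on $I^m/I^{m+1}$. For $x\in I^m$, the series
$\mathcal L(1+x)=p^{-1}\log\bigl(1+p\delta(1+x)(1+x)^{-p}\bigr)$ converges in $R'$ and is
congruent to $\delta(x)-x$ modulo $I^{m+1}$. The lemma follows because $R'$ is
$I$-adically complete.
\end{proof}

\begin{lemma}\label{lemma:exp}
$\exp(t)\in R'$ for every $t\in L$.
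\end{lemma}
\begin{proof}
Choose $N$ and $h\in p^2I$ such that $h$ has linear part $p^Nt$. Then $s=\ph(h)/p-h$
has no linear part. After multiplying by a power of $p$ we may assume that $s\in I^2$.
Let $u\in1+I^2$ satisfy $\mathcal L(u)=s$. The power series $h-\log u$ is fixed by
$\ph/p$. It is therefore linear, and equal to $p^Nt$. Thus $\exp(p^Nt)=\exp(h)/u$ lies
in $R'$.

It remains to show that if $t\in L$ and $q=\exp(pt)\in R'$, then $\exp(t)\in R'$. Since
$dq=pq\,dt$, the reduction of $q$ is a $p$th power in $\Frac(R'/p)$, and hence in $R'/p$
(\ref{prop:normal}). Write $q=r^p(1+py)$ with $r\in1+I$ and $y\in I$. Modulo $p^2$, the
equation $\ph(q)=q^p$ reads $p\ph(y)\equiv0$. So $y\in pI$. By Hensel's lemma,
$1+py=(1+px)^p$ for some $x\in I$. Then $\exp(t)=r(1+px)$.
\end{proof}

\begin{prop}\label{prop:torus}
The map $O[[L]]\to R'$ given by $q_i\mapsto\exp(t_i)$ is an isomorphism. It commutes
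with $\ph$ and with $W$.
\end{prop}
\begin{proof}
The map is clearly injective and equivariant. Let $\mathfrak b\subset R'$ be the ideal
generated by the $q_i-1$. It is stable under $\delta$, so its minimal primes are
horizontal (\ref{fact:delta}). The map $f$ takes those of maximal dimension to one
another. One of them is thus periodic and passes through $o'$. Since the $q_i-1$ are
coordinates at $o'$, we get $\dim R'/\mathfrak b=1$. So $R'/(\mathfrak b,p)$ is Artinian,
and $R'$ is finite over $O[[L]]$.

The extension is unramified at $p$, because the forms $dq_i/q_i=\omega_i$ are a basis
of the differentials there. The divisors at which it ramifies are the zeros of
$\eta=\omega_1\wedge\dots\wedge\omega_n$. As $\ph^*\eta=p^n\eta$, they form a finite set
$\Lambda$ with $f^{-1}\Lambda\subset\Lambda$. By \ref{lemma:periodic} they pass through
$o'$, where $\eta$ does not vanish. So $\Lambda$ is empty. By purity, $R'$ is \'etale over
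$O[[L]]$, and the two rings are equal.
\end{proof}

\chapter{Proofs of the main theorems}\label{cha:proofs}

\section{Proof of Theorem~\ref{thm:dyn}}

\begin{proof}
That (1) implies (2) follows from \ref{prop:W} and \ref{prop:torus}; the case $n=0$ is
trivial. Conversely, let $R=O[[L]]^W$. Then $\ph$ is an automorphism of the completion
$K[[t_1,\dots,t_n]]^W$ at $o$, so it is \'etale there. Let $\nu(D)$ be the ramification
index of $O[[L]]$ over the divisor $D$. Since $\ph$ is \'etale on $O[[L]][1/p]$, we have
$\nu(f(D))=e(D)\nu(D)$. All the images of a critical divisor thus lie in the finite set
where $\nu>1$.

Finally, $W$ acts faithfully on $k[[L]]$, so $O[[L]]$ is unramified over $R$ at $p$. The
forms $dq_i/q_i$ identify $L$ with the fixed lattice of $\ph_1$ in $\Omega\otimes_R\cO$,
and $W$ with the image of the Galois group in $\GL(L)$. This description depends only on
$(R,\ph)$.
\end{proof}

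\section{Proof of Theorem~\ref{thm:main}}

The operations $\psi^l$, $p\nmid l$, enter only through the following lemma.

\begin{lemma}\label{lemma:pcf}
In a normal $p$-adic $\lambda$-domain, $\ph=\psi^p$ is postcritically finite.
\end{lemma}
\begin{proof}
Let $U$ be the affinoid neighbourhood of $o$, in the rigid generic fibre of $R$, on
which all elements of $I$ have absolute value at most $|p|$. By \eqref{eq:contract},
the elements of $\ph^j(I)$ are bounded by $|p|^{j+1}$ on $U$, and the orbit of every
point of the generic fibre converges to $o$.

Let $\ell\in P_d$, and choose $h\in R[1/p]$ congruent to $\ell$ modulo $I^{d+1}$. Then
$\ph(h)-p^dh\in I^{d+1}R[1/p]$. Hence $p^{-jd}\ph^j(h)$ converges uniformly on $U$, to a
function whose expansion at $o$ is $\ell$. Applied to generators of $P(R)$, this gives
an analytic map from a neighbourhood of $o$ to the cone $\Spec P(R)$. It is an
isomorphism on completed local rings, and so a local isomorphism. Thus $o$ has a
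neighbourhood $U_0$ on which the closed unit disc acts analytically by weighted scaling,
with $\psi^l$ acting as the scalar $l$.

Fix $l>1$ prime to $p$. The automorphism $\psi^l$ commutes with $\ph$, so it permutes
the critical divisors. After replacing $l$ by a power, we may assume that it fixes each
of them. Let $D$ be critical, and choose $j$ so large that $Z=f^j(D)$ has a zero
$y\in U_0$. The ideal $Z$ is stable under $\psi^l$. For $h\in Z$, the analytic function
$c\mapsto h(c\cdot y)$ on the closed unit disc therefore vanishes at all powers of $l$.
So it is identically zero, and $h(o)=0$. Thus $Z$ passes through $o$.

The ideal generated by $Z$ in the completion of $P(R)$ is stable under $\psi^l$, and
hence homogeneous. It is then stable under $\ph$. By faithful flatness $\ph(Z)\subset Z$,
so $f(Z)=Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) The operations extend to the normalization $R^\nu$, which is a Frobenius domain
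(\ref{prop:normalization}). Let $k'$ be its residue field. Normalization commutes with
completion at $I$. So the completion of $R^\nu[1/p]$ at its fixed point is the
completion of a factor of the graded ring $P(R)^\nu$, and $\psi^k$ still acts as $k^d$
in degree $d$. In particular $\ph$ is trivial on the residue field $\Witt(k')[1/p]$, so
$k'=\F_p$. Thus $R^\nu$ is a $p$-adic $\lambda$-domain, and we may assume that $R$ is
normal.

Let $O=\Witt(\overline\F_p)$ and $R_O=R\widehat\otimes_{\Z_p}O$, with
$\ph=\psi^p\otimes\sigma$. This ring is local and normal (\ref{fact:comm}), hence a
Frobenius domain. The map $\ph$ is \'etale at $o$ by \ref{defn:lambda}.(2). It is
postcritically finite by \ref{lemma:pcf}, since its critical divisors lie over those of
$R$, and only finitely many divisors of $R_O$ lie over a given divisor of $R$. By
\ref{thm:dyn}, $R_O=O[[L]]^W$.

Completing at $o$ gives $\prod_dP_d\otimes K=K[[t_1,\dots,t_n]]^W$. The solutions of
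$\ph(x)=p^dx$ form $P_d$ on the left and $\Sym^d(L[1/p])^W$ on the right. Hence
\begin{equation}\label{eq:P}
P(R)=\Q_p[t_1,\dots,t_n]^W .
\end{equation}
The ring $R$ is the set of fixed points of $1\otimes\sigma$ in $R_O$. By \eqref{eq:P} it
equals $O[[L]]^W\cap\Q_p[[t_1,\dots,t_n]]=\Z_p[[L]]^W$. Moreover $\psi^k$ is induced by
$t_i\mapsto kt_i$, that is, by $q_i\mapsto q_i^k$. Uniqueness follows from
\ref{thm:dyn}.

(2) Necessity follows from \ref{fact:pcg}. If $R$ is normal and $P(R)$ is polynomial,
then $W$ is a reflection group, by \eqref{eq:P} and the theorem of Shephard and Todd. So
$(W,L)$ belongs to a connected $p$-compact group $X$, and $R\cong K^0(BX;\Z_p)$
(\ref{fact:pcg}). For odd $p$, the pair $(W,L)$ determines $X$. If $R$ is a power series
ring, then $P(R)$ has a regular completion and is therefore polynomial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spaces}]
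The ring $K^0(Y;\Z_p)$ is complete for the skeleton filtration, and $\psi^k$ acts by a
power of $k$ on each filtration quotient. The Chern character identifies the completion
in \ref{defn:lambda}.(2) with $\prod_dH^{2d}(Y;\Q_p)$. So \ref{thm:main} and
\eqref{eq:P} apply.
\end{proof}

\section{Proof of Theorem~\ref{thm:integral}}

We realize $R$ at each prime and glue the results with an arithmetic square, as is done
for a particular example in \cite{ABGP}.

\begin{proof}
The operation $\psi^k$ acts as $k^d$ on the $d$th quotient of the $\gamma$-filtration.
So $\Q[[x_1,\dots,x_n]]$ is the product of the eigenspaces of these operations. It is
thus the completion of a graded polynomial algebra $P=\Q[\ell_1,\dots,\ell_n]$, where
$\ell_i$ has some weight $d_i\ge1$. Each $R_p=\Z_p[[x_1,\dots,x_n]]$ is a $p$-adic
$\lambda$-domain. By \ref{thm:main}, $R_p=K^0(BX_p;\Z_p)$ for a connected $p$-compact
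group $X_p$, and the Chern character identifies $P\otimes\Q_p$ with
$H^*(BX_p;\Z_p)\otimes\Q$.

Let $d=\max_id_i$. The Weyl group of $X_p$ has order $\prod_id_i$. For $p>d$, the ring
$H^*(BX_p;\Z_p)$ is therefore polynomial (\ref{fact:pcg}), and it is the associated
graded ring of $R_p$ for the weight filtration. Modulo weights greater than $d$, the
change of coordinates between the $x_i$ and the $\ell_i$ has only finitely many
denominators. So the $\ell_i$ are polynomial generators of $H^*(BX_p;\Z_p)$ for almost
all $p$. After multiplying them by an integer, we may assume that they come from
$H^*(BX_p;\Z_p)$ for all $p$. They define the left-hand map in
$$\prod_pBX_p\longrightarrow\prod_iK(\widehat\Z,2d_i)\longleftarrow\prod_iK(\Z,2d_i).$$
On a given homotopy group this map has finite kernel and cokernel at each prime, and it
is bijective at almost all primes.

Let $B$ be the homotopy pullback. Since $\Z$ is dense in $\widehat\Z$ and $\widehat\Z/\Z$
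is uniquely divisible, $B$ is simply connected and has $p$-completion $BX_p$. It has
finite type, and $H^*(B;\Q)=P$. For every $p$, the mod $p$ homology of $\Omega B$
vanishes above degree $\sum_i(2d_i-1)$. So the total integral homology of $\Omega B$ is
finitely generated, and $\Omega B$ is homotopy equivalent to a finite complex by
Notbohm's theorem \cite{No}.

As $B$ has no rational cohomology in odd degrees, the arithmetic square for $K$-theory
identifies $K^0(B)$ with the set of elements of
$K^0(B;\Q)=\Q[[x_1,\dots,x_n]]$ that lie in $R_p$ for every $p$. This set is $R$. The
identification respects the Adams operations, and hence the $\lambda$-operations,
because $R$ is torsion free.
\end{proof}

\chapter{Miscellaneous}\label{cha:misc}

For reference we list the known results that were used above.

\section{Frobenius lifts}

\begin{fact}\label{fact:delta}
See \cite[\S2]{BS}. The operator $\delta$ satisfies $\delta(1)=0$ and
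$$\delta(xy)=x^p\delta(y)+y^p\delta(x)+p\delta(x)\delta(y),\qquad
\delta(x+y)=\delta(x)+\delta(y)+\frac{x^p+y^p-(x+y)^p}{p}.$$
A ring $A$ with such an operator has a natural homomorphism $A\to\Witt(A/p)$ that lifts
the reduction map and commutes with Frobenius. If $A\ne0$, then $p$ is not nilpotent in
$A$. For a prime $\fq\ni p$ of a Noetherian $A$, the operator extends to $A_\fq$ and to
its completed strict henselization. In particular, no minimal prime of $A$ contains $p$.
\end{fact}

\begin{fact}\label{fact:semi}
See \cite[4.1]{Ka} and \cite[A1.2]{Fo}. Let $\cO$ be a complete discrete valuation ring
with uniformizer $p$, separably closed residue field and a Frobenius lift. Its fixed
ring is $\Z_p$. A finitely generated $\cO$-module $M$ with a semilinear operator whose
linearization is bijective equals $M_0\otimes_{\Z_p}\cO$, where $M_0$ is the set of fixed
elements. If the residue field is algebraically closed, Fitting's lemma splits any
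finitely generated module with a semilinear operator into such a module and one on which
the operator is topologically nilpotent.
\end{fact}

\section{Commutative algebra}

\begin{fact}\label{fact:comm}
See \cite{St}. Complete Noetherian local rings are excellent. For reduced excellent local
rings, normalization is finite and commutes with completion. Normality is preserved by
strict henselization and by completed unramified extension of the coefficient ring.
\emph{Abhyankar's lemma}: in residue characteristic zero, a compositum of two extensions
of a discrete valuation ring with the same ramification index is unramified over both.
\emph{Purity}: a normal domain that is a finite extension of a regular local ring, and is
unramified in codimension one, is \'etale over it. The different of a finite, generically
separable extension of discrete valuation rings is the Fitting ideal of its module of
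relative differentials.
\end{fact}

\begin{fact}\label{fact:diff}
See \cite{Ku}. Let $R\supset O$ be a complete Noetherian local domain of dimension $n+1$
with residue field $k$. Its module $\Omega$ of continuous differentials is finitely
generated of rank $n$. It has the usual conormal sequences, and $\Omega_F$ is compatible
with finite extensions of $F$. At a closed point of $\Spec R[1/p]$, the fibre of $\Omega$
is the cotangent space. The module $\Omega$ is free at the regular points of $R[1/p]$ and
at the regular points of $R/p$. If $R$ is normal and $D$ is a divisor with uniformizer
$\pi$, then a basis of $\Omega_D$ is given by $d\pi$ together with the differentials of
$n-1$ elements that give a basis for $\Frac(R/D)$. It follows that the Jacobian of a
finite map of ramification index $e$ vanishes to order $e-1$.
\end{fact}

\section{$p$-compact groups}

\begin{fact}\label{fact:pcg}
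Let $X$ be a connected $p$-compact group with Weyl group $W$ and character lattice $L$.
Then $W$ is a reflection group, $H^*(BX;\Z_p)\otimes\Q=\Sym(L[1/p])^W$ is polynomial on
generators of degrees $2d_i$, and $H^*(X;\F_p)$ vanishes above degree $\sum_i(2d_i-1)$
\cite{DW,AGMV}. If $p\nmid|W|$, then $H^*(BX;\Z_p)=\Sym(L)^W$ is polynomial. In all cases
$K^*(BX;\Z_p)=\Z_p[[L]]^W$ \cite{JO}. Every finite $\Z_p$-reflection group underlies a
root datum, and so arises from some $X$; for odd $p$ this $X$ is unique \cite{AGMV,AG}.
For $p=2$ it need not be, as $\mathrm{SO}(2n+1)$ and $\mathrm{Sp}(n)$ show \cite{M}.
\end{fact}

\end{document}
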